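# Koszul Galois Cohomology of Two-Dimensional Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a field containing a primitive $\ell$-th root of unity. A conjecture of Positselski predicts that the mod $\ell$ Galois cohomology algebra of $K$ is Koszul. We prove this for the fraction field of any excellent two-dimensional henselian local domain with finite or separably closed residue field, at every prime $\ell$ invertible in the ring. We also prove it at the prime $3$ for every field of cohomological dimension two, and hence for the function field of every complex surface. In the latter case, and in the strictly henselian case, the algebra is universally Koszul.

## Introduction

Let $K$ be a field, let $\ell$ be a prime different from its characteristic, and let $A(K)=K^M_*(K)/\ell$ be the Milnor ring of $K$ modulo $\ell$. For two classes of fields attached to surfaces, we show that $\mathbb F_\ell$ has a linear free resolution over $A(K)$; that is, $A(K)$ is Koszul. The first class consists of all fields of cohomological dimension at most two, at the prime $\ell=3$ (Theorem 2.4). The second consists of fraction fields of two-dimensional henselian local domains such as $\mathbb C[[x,y]]$, $\mathbb F_q[[x,y]]$ and $\mathbb Z_p[[t]]$. Here $\ell$ is any prime which is invertible in the ring and satisfies $\mu_\ell\subset K$ (Theorem 4.7).

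When $\mu_\ell\subset K$, the norm residue theorem [14], [26] identifies $A(K)$ with $H^*(K,\mathbb F_\ell)$. In particular, Galois cohomology is a quadratic algebra. Positselski's conjecture, which goes back to his work with Vishik [22], is the stronger assertion that it is Koszul, see [21]. The conjecture determines the graded group algebra of the maximal pro-$\ell$ Galois group. It also plays the role of the $K(\pi,1)$ conjecture for mixed Tate motives with finite coefficients [20].

Positselski [21] proved the conjecture for local and global fields. Mináč, Pasini, Quadrelli and Tân proved it when the maximal pro-$\ell$ Galois group is of elementary type [17] or mild [18]. Mináč, Palaisti, Pasini and Tân [16] studied a stronger property in this setting, Conca's universal Koszulity [3]. To our knowledge, the conjecture was not known at any odd prime for $\mathbb C(x,y)$, or for the fraction fields of the three rings above.

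In cohomological dimension two, we reduce universal Koszulity to a statement about generators for $K_2$ of Kummer extensions (Proposition 2.2). For cubic extensions, that statement is classical [1], [13]. For a strictly henselian local domain, we obtain universal Koszulity at every prime by splitting Brauer classes with norms from a prescribed Kummer extension (Theorem 5.5). This refines the method of killing ramification used by Ford and Saltman [6], Saltman [24], and Colliot-Thélène, Ojanguren and Parimala [2].

A finite residue field gives a fraction field of cohomological dimension three, and a different argument is needed. We approximate $A(K)$ by algebras glued from the cohomology of the curves in the closed fibre of a resolution, and we build linear resolutions over the glued algebras. Decomposing cohomology along a closed fibre is a familiar device; see Saito [23] and Harbater, Hartmann and Krashen [11].

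We do not prove the conjecture for all fields. In particular, our arguments leave open the field $\mathbb C(x,y)$ for $\ell\ge5$, and the case where $\ell$ is the residue characteristic.

**Conventions.** All fields have characteristic different from $\ell$. Algebras are graded-commutative $\mathbb F_\ell$-algebras with $A_0=\mathbb F_\ell$, and their components may have infinite dimension. Modules and ideals are graded, and $M(-1)_n=M_{n-1}$. Symbols are written $\{a_1,\dots,a_n\}\in A_n(K)$. If $\mu_\ell\subset K$, we fix a generator of $\mu_\ell$, and identify $A(K)$ with $H^*(K,\mathbb F_\ell)$ and $A_2(K)$ with $\operatorname{Br}(K)[\ell]$. Cohomology of schemes is étale, with coefficients in $\mathbb F_\ell$ unless indicated. Our references for standard facts are [9], [15] and [25].

## 1. Linear Resolutions

In this section, we set up the inductive procedure that produces all of our resolutions. It is a form of the Koszul filtrations of Conca, Trung and Valla [4] and Piontkovski [19].

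**1.1.** A module $M$ over an algebra $A$ *has a linear resolution* if $\operatorname{Tor}^A_i(\mathbb F_\ell,M)$ is concentrated in degree $i$ for every $i$. An ideal is *linear* if it is generated by a subspace of $A_1$. The algebra $A$ is *Koszul* if $\mathbb F_\ell$ has a linear resolution. It is *universally Koszul* if it is generated by $A_1$, and $A/J$ has a linear resolution for every linear ideal $J$. Taking $J=A_+$ shows that universally Koszul algebras are Koszul.

Let $\mathcal M$ be a set of modules of the form $A/I$, with $I\subset A_+$. Call a module *$\mathcal M$-filtered* if it is the union of a continuous, well-ordered, ascending chain of submodules, starting from $0$, whose successive quotients have the form $M(-1)$ with $M\in\mathcal M$. Extensions of $\mathcal M$-filtered modules are $\mathcal M$-filtered.

**Lemma 1.2.** *Suppose that $I$ is $\mathcal M$-filtered whenever $A/I\in\mathcal M$. Then every member of $\mathcal M$ has a linear resolution.*

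*Proof.* We show by induction on $i$ that $\operatorname{Tor}_i(\mathbb F_\ell,M)$ lies in degree $i$ for all $M\in\mathcal M$. This is clear for $i=0$.

Assume it for $i$. Since Tor commutes with filtered colimits, transfinite induction shows that $\operatorname{Tor}_i(\mathbb F_\ell,N)$ lies in degree $i+1$ for every $\mathcal M$-filtered module $N$. Now $\operatorname{Tor}_{i+1}(\mathbb F_\ell,A/I)$ embeds in $\operatorname{Tor}_i(\mathbb F_\ell,I)$, so the assertion holds for $i+1$. ∎

**1.3.** Let $A$ be generated by $A_1$. For $x\in A_1$, put $x^\perp=\{y\in A_1\mid xy=0\}$. We shall be concerned with the condition
$$A_2=x^\perp\cdot A_1\quad\text{for every }x\in A_1. \tag{$\perp$}$$

**Proposition 1.4.** *Condition $(\perp)$ holds if and only if $A$ is universally Koszul and $A_3=0$. In that case, let $\mathcal L$ be the set of quotients of $A$ by linear ideals. Then $J'/J$ is $\mathcal L$-filtered for all linear ideals $J\subset J'$.*

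*Proof.* Assume $(\perp)$. Then $xA_2=0$ for all $x\in A_1$, so $A_3=0$.

Let $I$ be a linear ideal and $x\in A_1\setminus I$. The proper ideal $(I:x)=\{a\mid ax\in I\}$ contains $x^\perp$. Its elements of degree one therefore generate all of $A_2$, so it is linear. Moreover,
$$(I+Ax)/I\cong \bigl(A/(I:x)\bigr)(-1).$$
Adjoining to $J$, one at a time, the members of a well-ordered basis for a complement of $J_1$ in $J_1'$ gives the required filtration. Lemma 1.2 now shows that $A$ is universally Koszul.

Conversely, suppose that $A$ is universally Koszul and $A_3=0$. For nonzero $x\in A_1$, we have
$$\operatorname{Tor}_2(\mathbb F_\ell,A/Ax)\cong\bigl(\mathbb F_\ell\otimes_A\operatorname{Ann}(x)\bigr)(-1).$$
Hence $\operatorname{Ann}(x)$ is generated by $x^\perp$. Since it contains $A_2$, condition $(\perp)$ follows. ∎

## 2. Kummer Extensions

We now interpret condition $(\perp)$ for fields of cohomological dimension two, and verify it at the prime $3$.

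**2.1.** Let $f\in K^*$ be an element which is not an $\ell$-th power, and let $E=K(\theta)$, where $\theta^\ell=f$. Then $[E:K]=\ell$. Write $N:A(E)\to A(K)$ for the transfer. By the projection formula,
$$\{f,Nu\}=N\{\theta^\ell,u\}=0\qquad(u\in E^*).$$
Thus norms from $E$ lie in $\{f\}^\perp$. If $\mu_\ell\subset K$, every element of $\{f\}^\perp$ is the class of a norm, by the splitting criterion for cyclic algebras.

Let $\Delta(E/K)\subset A_2(E)$ be the subgroup generated by the symbols $\{u,g\}$ with $u\in E^*$ and $g\in K^*$. Since $N\{u,g\}=\{Nu,g\}$, we have
$$N\bigl(\Delta(E/K)\bigr)\subset\{f\}^\perp\cdot A_1(K),$$
with equality if $\mu_\ell\subset K$.

**Proposition 2.2.** *Let $\operatorname{cd}_\ell K\le2$. If $\Delta(E/K)=A_2(E)$ for every $E$ as in 2.1, then $A(K)$ satisfies $(\perp)$. The converse holds if $\mu_\ell\subset K$.*

*Proof.* Put $\mu=\mu_\ell^{\otimes2}$. The Merkurjev–Suslin theorem [14] and Shapiro's lemma identify $N:A_2(E)\to A_2(K)$ with the map on $H^2(K,-)$ induced by the surjection $\operatorname{Ind}_E^K\mu\to\mu$. Since $\operatorname{cd}_\ell K\le2$, the functor $H^2(K,-)$ is right exact on $\ell$-torsion modules. So $N$ is onto, and the first assertion follows from 2.1.

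Now assume $(\perp)$ and $\mu_\ell\subset K$, and let $\sigma$ generate $\operatorname{Gal}(E/K)$. Applying $H^2(K,-)$ to the exact sequence
$$\operatorname{Ind}_E^K\mu\xrightarrow{\ \sigma-1\ }\operatorname{Ind}_E^K\mu\longrightarrow\mu\longrightarrow0$$
gives $\ker N=(\sigma-1)A_2(E)$. By 2.1, $N$ maps $\Delta(E/K)$ onto $A_2(K)$. Hence $\sigma-1$ acts surjectively on $A_2(E)/\Delta(E/K)$. As $(\sigma-1)^\ell=0$, this quotient vanishes. ∎

The next lemma is an argument of Bass and Tate [1]; for extensions of degree at most three, see also Merkurjev [13].

**Lemma 2.3.** *Suppose that every polynomial over $K$ of degree at most $\ell/2$ splits into linear factors. Then $\Delta(E/K)=A_2(E)$.*

*Proof.* Let $W\subset E$ be the span of the powers $\theta^i$ with $0\le i\le\ell/2$. Since $2\dim W>\ell$, we have $W\cap uW\ne0$ for each $u\in E^*$. Thus $u$ is a quotient of two elements of $W$. It follows that $E^*$ is generated by $K^*$ and the elements $\theta-a$, $a\in K$.

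For $a\ne b$, the elements $(\theta-a)/(b-a)$ and $(\theta-b)/(a-b)$ add up to $1$. Expanding the resulting Steinberg relation shows that $\{\theta-a,\theta-b\}\in\Delta(E/K)$. Finally, $\{\theta-a,\theta-a\}=\{\theta-a,-1\}$. ∎

The hypothesis of the lemma is empty when $\ell\le3$. Together with Propositions 1.4 and 2.2, the lemma yields the following.

**Theorem 2.4.** *For every field $K$ with $\operatorname{cd}_3K\le2$, the algebra $K^M_*(K)/3$ is universally Koszul. More generally, $A(K)$ satisfies $(\perp)$ whenever $\operatorname{cd}_\ell K\le2$ and $K$ has no extension of degree $d$ with $2\le d\le\ell/2$.* ∎

**Example 2.5.** No roots of unity are required in Theorem 2.4. At the prime $3$, it applies to the function field of any surface over an algebraically closed or real closed field. It also applies to the function field of any curve over a field $k$ with $\operatorname{cd}_3k\le1$, for instance $k=\mathbb Q^{\mathrm{ab}}$.

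**Remark 2.6.** For $K=\mathbb C(x,y)$ and $\ell\ge5$, Propositions 1.4 and 2.2 show that universal Koszulity is equivalent to the equalities $\Delta(E/K)=A_2(E)$. We do not know whether these hold.

## 3. Function Fields of Curves

This section collects what we need about the fields that occur along the closed fibre of a resolution.

**3.1.** Let $v$ be a discrete valuation of $K$, with uniformizer $\pi$ and residue field $\kappa$. If $K$ is henselian, then $A(K)$ is a free $A(\kappa)$-module with basis $1,\{\pi\}$. In general there is a residue map $\partial_v:A_2(K)\to A_1(\kappa)$, sending $\{a,b\}$ to the class of $(-1)^{v(a)v(b)}a^{v(b)}/b^{v(a)}$. On passing to a finite extension, residues are multiplied by the ramification index.

If $\ell\mid v(g)$, let $\bar g\in A_1(\kappa)$ be the class of $g\pi^{-v(g)}$. We say that $g$ *kills the residue of $\beta$ at $v$* if either $\ell\nmid v(g)$, or $\ell\mid v(g)$ and $\partial_v\beta$ is a multiple of $\bar g$. In both cases, $\beta$ has zero residue at every valuation of $K(g^{1/\ell})$ above $v$. A zero residue is killed by every $g$.

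Recall also that if $\mu_\ell\subset K$, then a class in $A_2(K)$ which vanishes over $K(g^{1/\ell})$ has the form $\{u,g\}$.

**Proposition 3.2.** *Let $k$ be a finite field or a perfect pseudo algebraically closed field. Let $F$ be a finitely generated extension of $k$ of transcendence degree one, with $\mu_\ell\subset F$. Then $A(F)$ satisfies $(\perp)$.*

*Proof.* We have $\operatorname{cd}_\ell k\le1$, so $\operatorname{cd}_\ell F\le2$. If $L$ is a finite extension of $F$, a class in $A_2(L)$ vanishes as soon as its residues at all places of $L/k$ vanish. This is Hasse's theorem when $k$ is finite, and Efrat's theorem [5] in the other case.

Let $E/F$ be as in 2.1, and let $\beta\in A_2(E)$. Only finitely many places $v$ of $F$ lie below a place where $\beta$ has nonzero residue. At each of these, impose a condition on $g\in F^*$ as follows.

- If $v$ is unramified in $E$, require $v(g)=1$.
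- If $v$ is ramified, there is a single place $w$ above it, with the same residue field. Require that $v(g)=0$ and $\bar g=\partial_w\beta$.

Such an element $g$ exists by weak approximation, and it kills every residue of $\beta$. Hence $\beta=\{u,g\}$ for some $u\in E^*$. Now apply Proposition 2.2. ∎

**3.3.** Let $F$ be a field with $A_3(F)=0$, and let $S$ be a finite nonempty set of inequivalent discrete valuations of $F$. Write $F_x$ for the henselization at $x\in S$. We define two ideals of $A(F)$.

- $J_S$ is the kernel of $A(F)\to\prod_{x\in S}A(F_x)$.
- $J'_S$ is the sum of $A_2(F)$ and the space of all $\{a\}$ with $\ell\mid\operatorname{ord}_xa$ for every $x\in S$.

We also put $J'_\varnothing=A_+(F)$.

**Lemma 3.4.** *The map $A_n(F)\to\bigoplus_{x\in S}A_n(F_x)$ is onto for $n\ge1$, and the ideals $J_S$ and $J'_S$ are linear.*

*Proof.* By weak approximation, any class in $A_1(F_x)$ lifts to a class which is trivial at the other members of $S$. Taking products proves surjectivity.

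Let $\bar A$ be the quotient of $A(F)$ by the ideal generated by $(J_S)_1$, so that $\bar A_1=\bigoplus_xA_1(F_x)$. We use the relation $\{z,1-z\}=0$, with $z$ approximating prescribed elements $z_x\in F_x$. Let $t_x$ be a uniformizer at $x$. Unless stated otherwise take $z_x=t_x^\ell$, so that $z$ and $1-z$ are both $\ell$-th powers in $F_x$.

Taking $z_x$ arbitrary at a single place shows that the Steinberg relations of $F_x$ hold in $\bar A$. Next take $z_x=at_x^{\ell m}$ and $z_y=1-bt_y^{\ell m}$, with $x\ne y$ and $m$ large. This shows that $A_1(F_x)\cdot A_1(F_y)=0$ in $\bar A$.

We obtain a surjection $\bigoplus_xA_2(F_x)\to\bar A_2$, whose composite with $\bar A_2\to\bigoplus_xA_2(F_x)$ is the identity. So the latter map is injective, and $J_S$ is linear.

Finally, $A_2(F_x)$ is generated by symbols with a unit entry. Hence $(J'_S)_1\cdot A_1(F)$ maps onto $\bigoplus_xA_2(F_x)$. It also contains the kernel $(J_S)_2$, and so equals $A_2(F)$. ∎

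## 4. Two-Dimensional Local Domains

In this section and the next, $R$ is an excellent henselian local domain of dimension two, with fraction field $K$ and residue field $k$. We assume that $\ell$ is invertible in $R$ and that $\mu_\ell\subset K$. Normalizing $R$ replaces $k$ by a finite extension and preserves all our hypotheses. So we may assume that $R$ is normal.

**4.1.** A *model* is a regular integral scheme $X$, projective and birational over $\operatorname{Spec}R$, whose reduced closed fibre $X_0$ is a divisor with simple normal crossings. Models exist by Lipman's theorem [12]. Any divisor on a model acquires simple normal crossings after finitely many blow-ups, centred above the points where it fails to have them.

By a *curve* we mean a prime divisor of $X$. It is *vertical* if it lies in $X_0$, and *horizontal* otherwise. A horizontal curve is finite over $R$. It is therefore the spectrum of a henselian local domain, and meets $X_0$ in a single point.

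Suppose that the closed point $x$ lies on just one vertical curve $C$. Complete a local equation $s$ of $C$ to a regular system of parameters $s,t$ at $x$. Then $t=0$ defines a regular horizontal curve, which we call a *transversal* at $x$.

**4.2.** Let $s,t$ be regular parameters at any closed point $x$ of $X$. By Gabber's absolute purity theorem [8], the algebra
$$H^*\bigl(\mathcal O^h_{X,x}[1/st]\bigr)$$
is a free $H^*(\kappa(x))$-module with basis $1,\{s\},\{t\},\{s,t\}$. When $x$ is a crossing point of a given divisor and $s,t$ define the two branches, we denote this algebra by $E_x$.

For a vertical curve $C$, let $K_C$ be the henselization of $K$ along $C$, and put $V_C=H^*(K_C)$. Call a point lying on two vertical curves a *node*. Fix $\pi_C\in K$ which is a uniformizer along $C$, and a local equation of $C$ at each node of $C$. This is possible because regular semilocal domains are factorial. Then
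$$V_C=A(\kappa(C))\oplus A(\kappa(C))\{\pi_C\}.$$

**4.3.** Let $D\supset X_0$ be a divisor with simple normal crossings. Blow up every node once. After this, any two vertical curves meet in at most one point. Moreover, the vertical curves fall into two *classes*, old and new, and each node joins curves of different classes.

Choose a transversal at each closed point of $X_0$ which is not a crossing point of $D$. For a finite set $T$ of such points, let $D_T$ be the union of $D$ and the corresponding transversals. Define
$$B=\varinjlim_T H^*(X\setminus D_T).$$
There are restriction homomorphisms $B\to A(K)\to V_C$.

**Lemma 4.4.** *Let $x$ be a node on $C$, and write $F=\kappa(C)$. There is a natural identification $E_x=A(F_x)\oplus A(F_x)\{\pi_C\}$, and hence a restriction map $V_C\to E_x$. Differences of these maps fit into a long exact sequence*
$$\cdots\to B_n\to\bigoplus_{C\ \mathrm{vertical}}(V_C)_n\to\bigoplus_{x\ \mathrm{node}}(E_x)_n\to B_{n+1}\to\cdots .$$

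*Proof.* Let $j$ be the inclusion of $X\setminus D_T$ in $X$, and let $\mathcal F_T$ be the restriction of $Rj_*\mathbb F_\ell$ to $X_0$. Since $R$ is henselian, proper base change gives $H^*(X\setminus D_T)=H^*(X_0,\mathcal F_T)$. The covering of $X_0$ by its components yields a long exact sequence
$$\cdots\to H^n(X\setminus D_T)\to\bigoplus_CH^n(C,\mathcal F_T)\to\bigoplus_{x\ \mathrm{node}}(E_x)_n\to\cdots .$$

Let $x\in C$ be a crossing point of $D_T$, with branches $s=0$ (the curve $C$) and $t=0$. The cohomology of $\mathcal F_T$ over $\operatorname{Spec}\mathcal O^h_{C,x}$ is $E_x$. Its cohomology over $\operatorname{Spec}F_x$ is that of the unramified extension of $K_C$ with residue field $F_x$, namely $A(F_x)\oplus A(F_x)\{s\}$.

By 3.1 and 4.2, both algebras are free over $H^*(\kappa(x))$ on $1,\{s\},\{t\},\{s,t\}$. So restriction from the first to the second is an isomorphism. This gives the stated identification. By excision, it also shows that the cohomology with supports $H^*_x(C,\mathcal F_T)$ vanishes.

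Let $C_T$ be the complement in $C$ of the crossing points of $D_T$. We conclude that
$$H^*(C,\mathcal F_T)=H^*(C_T,\mathcal F_T)=H^*(C_T,\mathcal F_\varnothing).$$
As $T$ grows, $C_T$ shrinks to the generic point of $C$, so the colimit of these groups is $V_C$. Passing to the colimit in the long exact sequence finishes the proof. ∎

For a node $x$ on $C$, let $\nu_C:(E_x)_1\to\mathbb F_\ell$ be the coefficient of $\{\pi_C\}$ in the basis of 4.2. If $C'$ is the other curve through $x$, then $\nu_C$ vanishes on $\{\pi_{C'}\}$, and restricts to $\operatorname{ord}_x$ on $A_1(\kappa(C'))$.

For the next two statements, assume that $A(\kappa(C))$ satisfies $(\perp)$ for every vertical curve $C$.

**Lemma 4.5.**

(i) *Let $S$ be the set of nodes on $C$, and let $e_x\in(E_x)_n$ for $x\in S$. If $n\ge2$, the family $(e_x)$ is the restriction of an element of $V_C$. If $n=1$, this holds exactly when $\nu_C(e_x)$ is independent of $x$.*

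(ii) *The kernel $Z$ of $B\to\prod_CV_C$ is concentrated in degree one.*

*Proof.* Write $e_x=a_x+b_x\{\pi_C\}$, and apply Lemma 3.4 to the families $(a_x)$ and $(b_x)$. A condition arises only when the $b_x$ have degree zero, and it is that they be equal. This proves (i).

For (ii), it suffices to show that $\bigoplus_C(V_C)_n\to\bigoplus_x(E_x)_n$ is onto for $n\ge1$. For $n\ge2$ this follows from (i). If $x\in C\cap C'$, then $(E_x)_1$ is spanned by the images of $A_1(\kappa(C))$ and $A_1(\kappa(C'))$. By Lemma 3.4, the classes used may be chosen to vanish at all other nodes. ∎

**Proposition 4.6.** *The algebra $B$ is Koszul.*

*Proof.* Fix a vertical curve $C_1$. List the curves in its class as $C_1,\dots,C_r$, and let $Q$ be the other class. We first describe the map $B\to V_{C_1}$ and its kernel.

Apply Lemma 4.4, together with Lemma 4.5(i) for the curves in $Q$. In degrees at least two, $B$ maps onto $\bigoplus_iV_{C_i}$. In degree one, a family $(v_i)$ lies in the image exactly when there are constants $m_{C'}\in\mathbb F_\ell$, $C'\in Q$, such that
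$$\nu_{C'}(v_i|_x)=m_{C'}\quad\text{whenever }x\in C_i\cap C'. \tag{$*$}$$
For any constants $m_{C'}$ and any $i$, these equations can be solved with $v_i\in A_1(\kappa(C_i))$, by weak approximation. Since each $C'$ meets $C_1$ at most once, $v_1$ may be prescribed arbitrarily. Thus $B\to V_{C_1}$ is onto.

Let $Z_i$ be the ideal of elements of $B$ which vanish in $V_{C_1},\dots,V_{C_i}$. The kernel of $B\to V_{C_1}$ has the filtration
$$Z_1\supset Z_2\supset\dots\supset Z_r\supset Z\supset0.$$
For $i\ge2$, the quotient $Z_{i-1}/Z_i$ is the image of $Z_{i-1}$ in $V_{C_i}$. Let $S_i$ be the set of nodes joining $C_i$ to a curve which meets one of $C_1,\dots,C_{i-1}$.

The image contains everything of degree at least two. By $(*)$, its part of degree one consists of those $v$ with $\nu_{C'}(v|_x)=0$ at each $x\in S_i$, where $C'$ is the other curve through $x$. Therefore
$$Z_{i-1}/Z_i\cong J'_{S_i}V_{C_i}+\{\pi_{C_i}\}V_{C_i}.$$
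Similarly, if $S(C')$ is the set of all nodes on $C'$, then
$$Z_r/Z\cong\bigoplus_{C'\in Q}J_{S(C')}V_{C'}.$$
Here $S(C')$ is nonempty, because $X_0$ is connected.

Let $\mathcal M$ be the set of $B$-modules
$$V_C/JV_C\qquad\text{and}\qquad V_C/(JV_C+\{\pi\}V_C),$$
where $C$ is vertical, $J$ is a linear ideal of $A(\kappa(C))$, and $\pi$ is any uniformizer of $K_C$. These are quotients of $B$, and $\mathbb F_\ell$ is one of them.

Since $V_C$ is free over $A(\kappa(C))$, Proposition 1.4 shows that $JV_C$ is $\mathcal M$-filtered. Using the basis $1,\{-\pi\}$ and the relation $\{\pi,-\pi\}=0$, we also get
$$(JV_C+\{\pi\}V_C)/JV_C\cong\bigl(V_C/(JV_C+\{-\pi\}V_C)\bigr)(-1).$$
So $JV_C+\{\pi\}V_C$ is $\mathcal M$-filtered as well.

By Lemma 3.4, the modules $Z_{i-1}/Z_i$ and $Z_r/Z$ are thus $\mathcal M$-filtered. So is $Z$, which is a direct sum of copies of $\mathbb F_\ell(-1)$ by Lemma 4.5(ii). Since $C_1$ was arbitrary, the kernel of every map $B\to V_C$ is $\mathcal M$-filtered. By the previous paragraph, the same is true of the kernel of $B\to M$ for each $M\in\mathcal M$. Lemma 1.2 now shows that $\mathbb F_\ell$ has a linear resolution over $B$. ∎

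**Theorem 4.7.** *Let $R$ be an excellent henselian local domain of dimension two in which $\ell$ is invertible, with residue field $k$ and fraction field $K\supset\mu_\ell$. Then $H^*(K,\mathbb F_\ell)$ is Koszul in each of the following cases:*

(i) *$k$ is finite;*

(ii) *$k$ is separably closed, or perfect and pseudo algebraically closed;*

(iii) *$\ell=3$ and $\operatorname{cd}_3k\le1$.*

*Proof.* The function field of a vertical curve is finitely generated of transcendence degree one over $k$. If $k$ is separably closed, its $A_2$ vanishes, so $(\perp)$ holds. In the other cases, $(\perp)$ holds by Proposition 3.2 or Theorem 2.4. Hence every algebra $B$ constructed as in 4.3 is Koszul.

The algebra $H^*(K)$ is the filtered colimit of the algebras $H^*(U)$, over the dense open subsets $U\subset\operatorname{Spec}R$. The bar complex commutes with filtered colimits. So any class of degree $j$ in $\operatorname{Tor}_i^{H^*(K)}(\mathbb F_\ell,\mathbb F_\ell)$ comes from some $H^*(U)$.

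Choose $X$ and $D$ as in 4.3, with $D$ containing the preimage of the complement of $U$. Then $H^*(U)\to H^*(K)$ factors through $B$, and the class vanishes if $j\ne i$. ∎

**Example 4.8.** The theorem applies to $\mathbb F_q[[x,y]]$ for $\ell\mid q-1$, and to $\mathbb Z_p[[t]]$ for $\ell\mid p-1$. In the second case, let $c\in\mathbb Z_p^*$ be a unit which is not an $\ell$-th power modulo $p$. Taking residues twice shows that $\{c,p,t\}\ne0$. So $A_3(K)\ne0$, and Proposition 1.4 does not apply to $A(K)$ itself.

## 5. The Strictly Henselian Case

We now assume that $k$ is separably closed, and verify condition $(\perp)$ for $A(K)$. Note that $-1$ is an $\ell$-th power in $K$. Every unit of a henselized local ring $\mathcal O^h_{X,x}$ at a closed point, or of the ring of a horizontal curve, is also an $\ell$-th power. We write $K_x$ for the fraction field of $\mathcal O^h_{X,x}$.

Part (ii) of the first lemma is well known; see [2].

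**Lemma 5.1.** *Let $X$ be a model. For each vertical curve $Z$, choose a transversal $H_Z$ at a point of $Z$ which is not a node.*

(i) *For every vertical curve $C$, there are $g\in K^*$ and integers $m_Z$ such that $\operatorname{div}g\equiv C+\sum_Zm_ZH_Z\pmod\ell$.*

(ii) *A class in $A_2(K)$ whose residues vanish along all curves of $X$ is zero.*

*Proof.* By proper base change,
$$H^2(X,\mu_\ell)=H^2(X_0,\mu_\ell)=\bigoplus_Z\mathbb Z/\ell.$$
The Kummer injection $\operatorname{Pic}(X)/\ell\to H^2(X,\mu_\ell)$ is given by the degrees on the vertical curves.

The degree of $H_Z$ on $Z$ is the degree of a finite extension of $k$, so it is prime to $\ell$. Its degree on any other vertical curve is zero. Hence the $H_Z$ generate $\operatorname{Pic}(X)/\ell$, which gives (i). It also follows that the Kummer map is onto, so $\operatorname{Br}(X)[\ell]=0$. By purity for the Brauer group of a regular surface [10], this gives (ii). ∎

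**Lemma 5.2.** *Let $D$ be a divisor with simple normal crossings on a model $X$, and let $\beta\in A_2(K)$ have no residues outside $D$. Let $n\in K^*$, and suppose that:*

(a) *$n$ kills the residue of $\beta$ along every component of $D$;*

(b) *near each crossing point of $D$, the divisor of $n$ is supported on $D$.*

*Then $\beta=\{n,g\}$ for some $g\in K^*$.*

*Proof.* Let $L=K(n^{1/\ell})$. We must show that $\beta$ vanishes over $L$. By Lemma 5.1(ii), it suffices to prove that $\partial_w\beta=0$, where $w$ is the valuation of a curve on a model of the normalization of $R$ in $L$. The valuation $w$ has a centre on $X$. If the centre is a curve, the residue vanishes by hypothesis (a) and 3.1.

Suppose the centre is a closed point $x$. Then $K_x$ embeds over $K$ in the henselization of $L$ at $w$. So it is enough to show that $\beta$ vanishes over $K_x(n^{1/\ell})$.

Choose regular parameters $s,t$ at $x$ such that $D$ is locally contained in $st=0$. The class $\beta$ is unramified on $\operatorname{Spec}\mathcal O^h_{X,x}[1/st]$. By 4.2, it equals $b\{s,t\}$ over $K_x$, for some $b\in\mathbb F_\ell$. We may assume $b\ne0$. Then both branches carry a nonzero residue, so $x$ is a crossing point of $D$.

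By (b), $\{n\}=i\{s\}+j\{t\}$ in $A_1(K_x)$. Let $C$ be the component $s=0$. The residue $\partial_C\beta$ has order $\pm b$ at $x$. If $i=0$, condition (a) forces $\bar n$ to have nonzero order modulo $\ell$ at $x$, so $j\ne0$. In any case, one of
$$\{n,t\}=i\{s,t\},\qquad\{s,n\}=j\{s,t\}$$
is a nonzero multiple of $\{s,t\}$. Both symbols vanish over $K_x(n^{1/\ell})$, and hence so does $\beta$. ∎

**5.3.** Fix $E=K(f^{1/\ell})$ as in 2.1. Call a curve $C$ on a model

- *ramified* if $\ell\nmid v_C(f)$;
- *inert* if $\ell\mid v_C(f)$ and $\bar f\ne0$;
- *split* if $\ell\mid v_C(f)$ and $\bar f=0$.

Along an inert curve, the valuation of a norm from $E$ is divisible by $\ell$.

Let $W$ be the union of the ramified curves, and let $Y\to X$ be the normalization of $X$ in $E$. At a closed point $x\notin W$, the function $f$ is a unit times an $\ell$-th power. Hence $Y\to X$ is étale outside $W$. For the same reason, all horizontal curves through such a point are split, and so are all exceptional curves obtained by blowing up above it.

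Let $D$ be a divisor with simple normal crossings containing $X_0$ and the support of $\operatorname{div}f$. A component of $D$ which is not ramified but meets $W$ is inert, since $\bar f$ has order prime to $\ell$ at the crossing.

**Lemma 5.4.** *Assume that any two components of $D$ meet in at most one point. Let $C$ be an inert vertical curve, and let $\rho\in A_1(\kappa(C))$. There is a norm $n\in N(E^*)$ with $v_C(n)=0$ and $\bar n=\rho$, whose divisor is supported on $W$ near each point of $C\cap W$.*

*Proof.* Let $\tilde C\subset Y$ be the curve above $C$. Since $\operatorname{Br}(\kappa(C))[\ell]=0$ by Tsen's theorem, there is $\bar u\in\kappa(\tilde C)^*$ whose norm represents $\rho$. If $C\cap W$ is empty, take $n$ to be the norm of any lift of $\bar u$ to the local ring of $\tilde C$.

Otherwise, let $x\in C\cap W$, and let $t$ be a local equation of $C$ at $x$. The field $E$ is generated by an $\ell$-th root of a suitable local equation $s$ of $W$. So there is a single point $y$ above $x$, and $Y$ is regular at $y$, with parameters $s^{1/\ell}$ and $t$.

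Let $\mathcal O$ be the semilocal ring of $Y$ at these points $y$. It is regular, hence factorial. Let $\sigma_y\in\mathcal O$ define the curve above $W$ which passes through $y$. By our assumption on $D$, the element $\sigma_y$ is a unit at the other points. Its restriction to $\tilde C$ is a uniformizer at $y$.

Put $b_y=\operatorname{ord}_y\bar u$. Then $\bar u\prod_y\sigma_y^{-b_y}|_{\tilde C}$ is a unit at each $y$, so it lifts to a unit $\varepsilon$ of $\mathcal O$. The norm of $\varepsilon\prod_y\sigma_y^{b_y}$ has the required properties. ∎

**Theorem 5.5.** *Let $K$ be the fraction field of an excellent, strictly henselian local domain of dimension two in which $\ell$ is invertible. Then $H^*(K,\mathbb F_\ell)$ is universally Koszul.*

*Proof.* Let $f$ and $E$ be as above, and let $\beta\in A_2(K)$. By 2.1 and Proposition 1.4, it suffices to write $\beta$ as a sum of symbols $\{n,g\}$ with $n\in N(E^*)$.

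Choose $X$ and $D$ as in 5.3, so that $\beta$ has no residues outside $D$. After blowing up each crossing point once, the hypothesis of Lemma 5.4 holds.

*Step 1: removing the residues on inert vertical curves.* For each such curve $C$, let $n_C$ be the norm given by Lemma 5.4 for $\rho=\partial_C\beta$. By Lemma 5.1(i), choose $g_C$ with
$$\operatorname{div}g_C\equiv C+\sum_Zm_{C,Z}H_{C,Z}\pmod\ell .$$
We take the transversals $H_{C,Z}$ at distinct points, which are not crossing points of $D$ and do not lie on horizontal components of $\operatorname{div}n_C$. The union $D'$ of $D$ and all these transversals has simple normal crossings.

The symbol $\{n_C,g_C\}$ has residue $\partial_C\beta$ along $C$. Along any other inert vertical curve, both entries have valuation divisible by $\ell$, so the residue is zero. Therefore
$$\beta'=\beta-\sum_C\{n_C,g_C\}$$
has zero residue along every inert vertical curve.

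*Step 2: locating the new residues.* We claim that $\partial_H\beta'=0$ for every curve $H\not\subset D'$ which meets $W$. Such a curve is horizontal, and its closed point $x$ lies in $W$. Fix $C$, and note that $\ell\mid v_H(g_C)$.

If $x$ lies on $C$ or on some $H_{C,Z}$, then $v_H(n_C)=0$ by our choices. Otherwise, $g_C$ is a unit times an $\ell$-th power at $x$, and so $\bar g_C=0$ in $A_1(\kappa(H))$. In both cases $\partial_H\{n_C,g_C\}=0$, which proves the claim.

Add to $D'$ the curves along which $\beta'$ has nonzero residue. By the claim, the resulting divisor has simple normal crossings near $W$. Resolve it by blow-ups away from $W$, and write $X$ and $D$ again for the new model and the reduced total transform.

The new exceptional curves are split. Hence every inert component of $D$ carrying a nonzero residue of $\beta'$ is horizontal. By 5.3, its closed point is a crossing with $W$.

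*Step 3: splitting $\beta'$ with one norm.* Above each split component of $D$, choose one of the $\ell$ curves of $Y$. These curves are disjoint from the preimage of $W$, so they lie in the regular locus of $Y$. Their sum is thus a Cartier divisor.

Consider the finite set of points of $Y$ lying above the crossing points and generic points of $D$. Since $Y$ is projective over $R$, our Cartier divisor has a single equation $u\in E^*$ near this set. Put
$$n=f\cdot N(u).$$
This is a norm, since $f=\pm N(f^{1/\ell})$ and $-1$ is an $\ell$-th power. It satisfies condition (b) of Lemma 5.2 by construction. We check condition (a) for $\beta'$.

- Along a ramified component, $v(n)=v(f)$ is prime to $\ell$.
- Along a split component, $v(n)\equiv1\pmod\ell$.
- Along an inert vertical component, the residue of $\beta'$ is zero.
- Along an inert horizontal component $H$, the function $N(u)$ is a unit at the closed point. So $\bar n=\bar f$, and this generates $A_1(\kappa(H))\cong\mathbb F_\ell$.

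Lemma 5.2 gives $\beta'=\{n,g\}$. Thus $\beta=\{n,g\}+\sum_C\{n_C,g_C\}$ has the required form. ∎

**Example 5.6.** For every prime $\ell$, the theorem applies to $\mathbb C((x,y))$ and its finite extensions. It also applies to the field of germs of meromorphic functions at any point of a normal complex surface.

## 6. Some Consequences

We close by recording what these results say about ideals in Galois cohomology and about Galois groups.

**6.1. Ideals.** In connection with Artin–Tate motives, Positselski [21] also studies the Koszulity of the ideal generated by a class of degree one, and of its annihilator. In a universally Koszul algebra, the annihilator of a nonzero class of degree one is linear, as we saw in the proof of Proposition 1.4. Since $\operatorname{Tor}_i(\mathbb F_\ell,J)=\operatorname{Tor}_{i+1}(\mathbb F_\ell,A/J)$ for every proper ideal $J$, we obtain:

**Corollary 6.2.** *Let $K$ and $\ell$ be as in Theorem 2.4 or Theorem 5.5, and let $c\in A_1(K)$ be nonzero. Let $J$ be either the ideal $cA(K)$ or the annihilator of $c$. Then $\operatorname{Tor}^{A(K)}_i(\mathbb F_\ell,J)$ is concentrated in degree $i+1$ for all $i$.* ∎

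**6.3. Group algebras.** Assume $\mu_\ell\subset K$, and let $G$ be the maximal pro-$\ell$ Galois group of $K$. By the norm residue theorem, $H^*(G,\mathbb F_\ell)=A(K)$. Write $I^n$ for the closure of the $n$-th power of the augmentation ideal of $\mathbb F_\ell[[G]]$.

Positselski and Vishik [22] proved that if the cohomology algebra of a conilpotent coalgebra is Koszul, then the associated graded coalgebra is Koszul and has the same cohomology. Applied to the coalgebra of locally constant functions on $G$, this gives:

**Corollary 6.4.** *Let $K\supset\mu_\ell$ be as in Theorem 2.4 or Theorem 4.7. Then the graded algebra of $\mathbb F_\ell[[G]]$ is the quadratic dual of $A(K)$. Explicitly, for each $n\ge2$, the continuous dual of $I^n/I^{n+1}$ is*
$$\bigcap_{i=1}^{n-1}\ker\Bigl(A_1(K)^{\otimes n}\longrightarrow A_1(K)^{\otimes(i-1)}\otimes A_2(K)\otimes A_1(K)^{\otimes(n-i-1)}\Bigr),$$
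*where the maps multiply adjacent factors.* ∎
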